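# Finite-Sum Nonsmooth Optimization with Incremental Centroids

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider minimizing an average of $n$ convex $1$-Lipschitz functions over the unit ball of $\mathbb R^d$ to accuracy $\epsilon$. The stochastic subgradient method uses $O(1/\epsilon^2)$ component subgradients and cutting-plane methods use $\tilde O(nd)$. The faster rates of SVRG, SARAH and their relatives rely on smoothness. We show that smoothness is not needed: a method that samples components uniformly has total complexity
$$\tilde O\big(n+\sqrt d/\epsilon\big).$$
With $\tilde O(n)$ subgradients it reaches accuracy $\sqrt d/n$ instead of $1/\sqrt n$. For $\operatorname{polylog}(n)\le d\le n$, no randomized algorithm with this budget does better, up to logarithms. We also determine the complexity, up to logarithms, for every $n$, $d$, $\epsilon$ and every Hölder exponent of the gradients, among methods whose index sequence does not depend on the instance. For weakly convex nonsmooth sums we obtain $\tilde O(n/\epsilon^2+\sqrt d/\epsilon^3)$.

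## 1 Introduction

The subject of this paper is the finite-sum problem
$$\min_{w\in X}\Big\{F(w)=\frac1n\sum_{i=1}^n f_i(w)\Big\},\tag{1}$$
where $X\subset\mathbb R^d$ is a known convex body. A query $(i,x)$ returns $f_i(x)$ and a fixed subgradient $\nabla f_i(x)$. Let $w_*$ be a minimizer and $F^*=F(w_*)$. The *total complexity* of a method is the number of queries it needs to output $\hat w\in X$ with $\mathbb E F(\hat w)-F^*\le\epsilon$.

For smooth components, variance reduction [1–5] replaces the product of $n$ and an accuracy term by a much smaller sum. Nguyen et al. [6] showed that SARAH attains the optimal such bound for nonconvex problems, assuming only average smoothness. We ask whether this last assumption can be dropped.

In unrestricted dimension it cannot. A single Lipschitz convex function already needs $\Omega(1/\epsilon^2)$ queries once $d\ge1/\epsilon^2$ [7]. But variance reduction is often applied with $n\gg d$, as in the experiments of [6], and that example says little about this regime.

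We work under one assumption that covers both smooth and nonsmooth components.

**Assumption 1.** Each $f_i:\mathbb R^d\to\mathbb R$ is convex, and there are $L,G\ge0$ such that
$$\|\nabla f_i(x)-\nabla f_i(y)\|\le L\|x-y\|+G\qquad\text{for all }x,y\in\mathbb R^d.$$

Smooth components have $G=0$ and Lipschitz components have $L=0$. We also fix a number $V\ge\operatorname{diam}(X)\sup_X\|\nabla F\|$, which appears only inside logarithms. The notation $\tilde O,\tilde\Theta$ hides factors polylogarithmic in the problem parameters. The *tangent* of $g$ at $z$ is the function $x\mapsto g(z)+\langle\nabla g(z),x-z\rangle$.

---

**Algorithm 1: Incremental Centroid Method (ICM)**

**Parameters:** averaging rate $\eta$, temperature $\theta$, weights $a_s>0$, inner loop size $m$, outer loop size $S$.

**Initialize:** $\tilde w_0\in X$, $A_0=0$, $\Psi_0(x)=\frac12\|x-\tilde w_0\|^2$.

**For** $s=1,\dots,S$:

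1. Set $A_s=A_{s-1}+a_s$, $\tau_s=a_s/A_s$, and
$$g_i(x)=A_sf_i\big((1-\tau_s)\tilde w_{s-1}+\tau_sx\big)-A_{s-1}f_i(\tilde w_{s-1}).$$
2. Query every $f_i$ at $\tilde w_{s-1}$. Let $M_i$ be the tangent of $g_i$ there. Write $M=\frac1n\sum_iM_i$ for the current average. Set $\bar x=\tilde w_{s-1}$.
3. **For** $t=0,\dots,m-1$:
   - Let $x_t$ be the mean of the density on $X$ proportional to $e^{-(\Psi_{s-1}+M)/\theta}$.
   - Draw $i_t$ uniformly from $[n]$.
   - Replace $M_{i_t}$ by the maximum of $M_{i_t}$ and the tangent of $g_{i_t}$ at $x_t$.
   - Set $\bar x\leftarrow(1-\eta)\bar x+\eta x_t$.
4. Set $\Psi_s=\Psi_{s-1}+M$ and $\tilde w_s=(1-\tau_s)\tilde w_{s-1}+\tau_s\bar x$.

**Output:** $\tilde w_S$.

---

ICM makes $S(n+m)$ queries. Like SARAH, each outer loop consists of one full pass followed by uniformly sampled components. ICM keeps a lower model of every component where SARAH keeps a gradient estimate. For Lipschitz components one outer loop suffices, and then $g_i=a_1f_i$.

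We call a method *oblivious* if its sequence of indices is drawn independently of the instance. Its query points and output may depend arbitrarily on all earlier replies. Uniform sampling, mini-batches, scheduled full gradients, cyclic orders and reshuffling are all allowed. Thus SGD, SAG, SVRG, SARAH, Katyusha and ICM are oblivious.

**Related Work:** For smooth convex components, the dimension-free complexity is $\tilde\Theta(n+\sqrt{n/\epsilon})$ [5, 8, 9]. For smooth nonconvex sums, the rate of [6, 10] is now known to be optimal under individual smoothness as well [11]. Restrictions on index selection similar to ours appear in the lower bounds of [9, 12], which also restrict the query points.

Without smoothness, Woodworth and Srebro [8] obtain $\tilde O(n+\sqrt n/\epsilon)$ using a proximal oracle for each component. Rodomanov, Jiang and Stich [13] give dimension-free rates for Hölder continuous gradients, which reduce to $1/\epsilon^2$ in the Lipschitz case. Dong et al. [14] use $\tilde O(\sum_id_i)$ subgradients when $f_i$ depends on $d_i$ coordinates. For general components this equals the cutting-plane bound.

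**Table 1.** Total complexity for convex $1$-Lipschitz components on the unit ball. The last column takes $d=n^{1/2}$ and $\epsilon=n^{-3/4}$ and omits logarithms.

| Method | Complexity | Additional requirement | Example |
|---|---|---|---|
| Stochastic subgradient [7] | $O(1/\epsilon^2)$ | None | $n^{3/2}$ |
| Cutting planes [7, 14] | $\tilde O(nd)$ | None | $n^{3/2}$ |
| Smoothing with acceleration [8] | $\tilde O(n+\sqrt n/\epsilon)$ | Proximal oracle | $n^{5/4}$ |
| **ICM (this paper)** | $\tilde O(n+\sqrt d/\epsilon)$ | **None** | $n$ |

Several ingredients of ICM are known.

- Keeping one model per component goes back to multicut methods [15] and appears in MISO [3].
- Querying a centroid is the center-of-gravity method [7].
- Gaussian-weighted centroids were used by Bubeck et al. [16] to chase nested convex bodies. They are the closest precedent for our factor $\sqrt d$. Similar regularized Gibbs measures appear in private optimization [17].
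- The outer loop is an estimate-sequence scheme in the form used in [18, 19].

The new step is Lemma 1, which shows that refining one component raises a potential linearly in that component's model error.

**Contributions:**

- *Nonsmooth.* We prove the bound $\tilde O(n+\sqrt d/\epsilon)$ for all $n$, $d$ and $\epsilon$, with no further additive term in $d$ (Theorem 1, Corollary 1). We derive strongly convex and nonconvex versions (Corollaries 2 and 3).
- *All degrees of smoothness.* We determine the complexity of oblivious methods for every Hölder exponent and dimension (Theorems 2 and 3). For every exponent below $1$, there is a third regime between the dimension-free and cutting-plane regimes.
- *Arbitrary algorithms.* We show that the accuracy $\sqrt d/n$ is optimal at budget $\tilde O(n)$ even with adaptive choice of indices (Theorem 4).

## 2 Nonsmooth Case: Convergence Analysis of ICM

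Without smoothness, subgradients at nearby points can be far apart, so the usual variance bounds fail. We track the soft minimum of the model instead:
$$\Phi(U)=-\theta\ln\int_Xe^{-U(x)/\theta}\,dx.$$
It is monotone in $U$, and $\Phi(U+c)=\Phi(U)+c$ for constants $c$.

### 2.1 A single outer loop

**Lemma 1.** Let $\Psi-\frac12\|\cdot\|^2$ be convex on $\mathbb R^d$. Let $g_1,\dots,g_n$ satisfy Assumption 1 with constants $L_g,G_g$. Let each $M_i$ be a maximum of at most $m$ tangents of $g_i$, and let $M$ be their average. Let $\pi\propto e^{-(\Psi+M)/\theta}$ on $X$ have mean $x$. Suppose that
$$12n\eta\le1,\qquad 1536\,\eta L_g\ln(2m)\le1,\tag{2}$$
and define
$$\delta=\begin{cases}0&\text{if }88\,\eta G_g\le\sqrt\theta,\\ 576\,\eta G_g^2&\text{otherwise.}\end{cases}\tag{3}$$
Fix $i$, and let $M^+$ be the average model after the tangent of $g_i$ at $x$ is included in $M_i$. Then
$$\Phi(\Psi+M^+)-\Phi(\Psi+M)\ \ge\ \eta\big(g_i(x)-\mathbb E_\pi M_i-\delta\big).$$

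To see the mechanism, take $L_g=0$ and let $\gamma=g_i(x)-\mathbb E_\pi M_i$. Concentration of $\pi$ gives a gain of order $\min\{\gamma/n,\gamma^2/G_g^2\}$. This is the familiar quadratic gain that leads to $1/\epsilon^2$. A Grünbaum-type inequality gives a gain of order $\min\{\gamma/n,\theta\}$, because the new tangent improves the model on a constant fraction of $\pi$. Since $\max\{\theta,\gamma^2/G_g^2\}\ge\gamma\sqrt\theta/G_g$, the better of the two gains is linear in $\gamma$.

In outer loop $s$, the functions $g_i$ satisfy Assumption 1 with $L_g=a_s\tau_sL$ and $G_g=a_sG$. Let $\delta_s$ be the resulting value of (3).

**Lemma 2.** Under Assumption 1, if (2) holds in outer loop $s$, then
$$\mathbb E\big[A_sF(\tilde w_s)-A_{s-1}F(\tilde w_{s-1})\big]\le\mathbb E\big[\Phi(\Psi_s)-\Phi(\Psi_{s-1})\big]+\delta_s+a_sVe^{-\eta m}.$$

### 2.2 Multiple outer loops

Summing Lemma 2 over $s$ leaves the total increase of $\Phi$. The dimension enters only there, through the difference $\tilde O(\theta d)$ between the soft minimum and the minimum.

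**Theorem 1 (Convex).** Suppose that Assumption 1 holds, $\mathbb E\|\tilde w_0-w_*\|^2\le R^2$, and $0<\epsilon\le V$. Put
$$\Lambda=\ln\frac{4V}\epsilon,\qquad B=\min\Big\{\frac{G^2R^2}{\epsilon^2},\ \sqrt{d\Lambda}\,\frac{GR}\epsilon\Big\}.$$
For a sufficiently large absolute constant $C$, run ICM with
$$S=\max\Big\{1,\Big\lceil\sqrt{\tfrac{LR^2}{n\epsilon}}\Big\rceil\Big\},\qquad a_s=\frac{8R^2s}{\epsilon S(S+1)},\qquad\theta=\frac{R^2}{2d\Lambda},$$
$$m=\Big\lceil C\Lambda\Big(n\ln(2n\Lambda)+\frac BS\Big)\Big\rceil,\qquad\eta=\frac\Lambda m.$$
Then $\mathbb EF(\tilde w_S)-F^*\le\epsilon$, and the total complexity is
$$O\Big(\Lambda\ln(2n\Lambda)\Big(n+\sqrt{nLR^2/\epsilon}\Big)+\Lambda B\Big).$$

Setting $L=0$ gives the main consequence.

**Corollary 1 (Lipschitz convex).** If each $f_i$ is convex and $G$-Lipschitz and $\operatorname{diam}(X)=O(R)$, then ICM has total complexity
$$\tilde O\big(n+\sqrt d\,GR/\epsilon\big).$$

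**Corollary 2 (Strongly convex).** If Assumption 1 holds and $F$ is $\mu$-strongly convex, then restarted ICM has total complexity
$$\tilde O\Big(n+\sqrt{\frac{nL}\mu}+\min\Big\{\frac{G^2}{\mu\epsilon},\ G\sqrt{\frac d{\mu\epsilon}}\Big\}\Big).$$

For nonconvex problems, suppose each $f_i+\frac\lambda2\|\cdot\|^2$ is convex. The standard stationarity measure is the gradient of the Moreau envelope $\hat F(w)=\min_x\{F(x)+\lambda\|x-w\|^2\}$. The stochastic subgradient method makes its norm at most $\epsilon$ with $O(\epsilon^{-4})$ queries [20].

**Corollary 3 (Nonsmooth nonconvex).** Let each $f_i$ be $G$-Lipschitz on $\mathbb R^d$ with $f_i+\frac\lambda2\|\cdot\|^2$ convex. Let $F(w_0)-\inf F\le\Delta$ and $\epsilon\le G$. A point $\hat w$ with $\mathbb E\|\nabla\hat F(\hat w)\|^2\le\epsilon^2$ can be found with total complexity
$$\tilde O\Big(\Big(1+\frac{\lambda\Delta}{\epsilon^2}\Big)\Big(n+\frac{\sqrt d\,G}\epsilon\Big)\Big).$$

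**Remark 1.** Computing $x_t$ needs no queries, since the density is explicit. When $L=0$, we may replace $x_t$ by any point of $X$ at expected distance at most $\zeta$ from it. The proof of Lemma 1 then applies unchanged with $\gamma=\mathbb E_\pi h$, and the final error increases by at most $\zeta\sup_X\|\nabla F\|$. Log-concave sampling [21] therefore gives a polynomial-time implementation of Corollary 1, for example when $X$ is a ball. An iteration is far more expensive than an SGD step, so our improvements concern queries only.

## 3 Hölder Case: Optimal Total Complexity

### 3.1 Oblivious methods

**Assumption 2.** The set $X$ is the ball of radius $R$ about $0$, and each $f_i$ is convex. For some $\nu\in[0,1]$ and $H>0$,
$$\|\nabla f_i(x)-\nabla f_i(y)\|\le H\|x-y\|^\nu\quad\text{for all }x,y,\qquad\|\nabla F(0)\|\le HR^\nu.$$

The last condition is a normalization that allows $V=4HR^{1+\nu}$. In all lower bounds, algorithms may query anywhere in $\mathbb R^d$, and $c>0$ denotes an absolute constant.

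**Theorem 2 (Lower bound).** Let $n\le N\le nd/400$. For every randomized oblivious method making $N$ queries, there is an instance satisfying Assumption 2 on which
$$\mathbb EF(\hat w)-F^*\ \ge\ c\,HR^{1+\nu}\,\frac{n^\nu\min\{N,d\}^{(1-\nu)/2}}{N^{1+\nu}}.$$
When $\nu=0$, its components are $H/2$-Lipschitz.

**Theorem 3 (Optimal complexity).** Let $Q=HR^{1+\nu}/\epsilon\ge3$. For all $n,d\ge1$ and $\nu\in[0,1]$, the optimal total complexity of oblivious methods under Assumption 2 is
$$\tilde\Theta\Big(n+\min\Big\{\big(n^\nu Q\big)^{\frac2{1+3\nu}},\ \ \big(n^\nu d^{\frac{1-\nu}2}Q\big)^{\frac1{1+\nu}},\ \ nd\Big\}\Big).\tag{4}$$
The lower bound has no logarithmic loss.

The first term of the minimum is the dimension-free rate of [13], and the third is the cutting-plane rate. The second is new. It coincides with the first when $\nu=1$, which is why it does not appear in the smooth theory.

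**Corollary 4 (Lipschitz convex).** For convex $G$-Lipschitz components on a ball of radius $R$, and $\epsilon\le GR/(5\sqrt n)$, the optimal total complexity of oblivious methods is
$$\tilde\Theta\Big(\min\Big\{\frac{G^2R^2}{\epsilon^2},\ \ n+\frac{\sqrt d\,GR}\epsilon,\ \ nd\Big\}\Big).$$

### 3.2 Adaptive choice of indices

The instances behind Theorem 2 may have only a few difficult components, and an adaptive method could concentrate on those. The next result uses instances in which the difficult components are hidden.

**Theorem 4 (Arbitrary algorithms).** Let $n\ge2$ and $k\ge1$ be integers with $320k^2\ln n\le d\le n$. For every randomized algorithm making at most $nk/256$ queries, there are convex $G$-Lipschitz components for which, on the ball of radius $R$,
$$\mathbb EF(\hat w)-F^*\ \ge\ \frac{c\,GR\sqrt d}{n\,k^{3/2}\sqrt{\ln n}}.$$

For polylogarithmic $k$, this matches Corollary 1 up to logarithms. For larger $k$ the two bounds differ by a factor of about $\sqrt k$. We do not determine the adaptive complexity in that range, and we do not claim that (4) holds there for adaptive methods. We also make no optimality claim for Corollary 3.

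# Appendix

## Useful Existing Results

**Lemma 3 ([22]).** Marginals of log-concave functions are log-concave.

**Lemma 4 ([23, 24]).**

(a) Let $\pi\propto e^{-U/\theta}$ on a convex body, with $U-\frac12\|\cdot\|^2$ convex. If $\varphi$ is $K$-Lipschitz and $r>0$, then $\pi(\varphi\le\mathbb E_\pi\varphi-r)\le e^{-r^2/(2\theta K^2)}$.

(b) If $u$ is uniform on the unit sphere of $\mathbb R^p$ and $v$ is fixed, then $\mathbb P(|\langle u,v\rangle|>\alpha\|v\|)\le2e^{-p\alpha^2/2}$.

## Upper Bounds

### Proof of Lemma 1

Let $h$ be the tangent of $g_i$ at $x$ minus $M_i$. It is concave. Since $x$ is the mean of $\pi$,
$$\gamma:=\mathbb E_\pi h=g_i(x)-\mathbb E_\pi M_i.$$
We have $M^+=M+h_+/n$, so
$$\Phi(\Psi+M^+)-\Phi(\Psi+M)=-\theta\ln\mathbb E_\pi e^{-h_+/(n\theta)}\ge0.\tag{5}$$
We may therefore assume $\gamma>\delta$. Put $y=6\eta\gamma/\theta$ and $p=\pi(h\le\gamma/2)$.

*Step 1: $p\le1-1/e$.* The set $\{(z,t):h(z)\ge t\}$ is convex. By Lemma 3, the function $T(t)=\pi(h\ge t)$ is log-concave. Also $\pi(T(h)\le u)\le u$ for $u\in[0,1]$. Jensen's inequality gives
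$$\ln T(\gamma)\ge\mathbb E_\pi\ln T(h)\ge\int_0^1\ln u\,du=-1.$$
Since $\gamma>0$, the claim follows.

*Step 2: $p\le e^{-y}$.* If $y\le0.45$, this follows from Step 1. Assume $y>0.45$. Then
$$\gamma\ge576\,\eta G_g^2.\tag{6}$$
In the second case of (3), this follows from $\gamma>\delta$. In the first case, $\gamma>0.075\,\theta/\eta\ge0.075\cdot88^2\,\eta G_g^2$.

Write $h=\min_jh_j$, where $h_j$ is the tangent at $x$ minus the stored tangent at a point $z_j$. Let
$$D_j=h_j(x)=\mathbb E_\pi h_j\ge\gamma,\qquad\sigma_j=\|\nabla h_j\|.$$

The minimum of the pieces with $\sigma_j\le2G_g$ is $2G_g$-Lipschitz and has mean at least $\gamma$. By Lemma 4(a) and (6), it is at most $\gamma/2$ with probability at most
$$e^{-\gamma^2/(32\theta G_g^2)}\le e^{-3y}\le\tfrac12e^{-y}.$$
If $G_g=0$ or there are no such pieces, this probability is zero.

Now take a piece with $\sigma_j>2G_g$, which is possible only if $L_g>0$. The difference between $g_i$ and its tangent at $z_j$ is nonnegative. At $x$ it has value $D_j$ and a subgradient of norm $\sigma_j$. Moving a distance $t$ against that subgradient and using Assumption 1 gives
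$$0\le D_j-t\sigma_j+G_gt+\tfrac12L_gt^2.$$
Taking $t=\sigma_j/(2L_g)$ yields $\sigma_j^2\le8L_gD_j$. By Lemma 4(a) and (2),
$$\pi(h_j\le\gamma/2)\le e^{-D_j^2/(8\theta\sigma_j^2)}\le e^{-\gamma/(64\theta L_g)}\le e^{-4y\ln(2m)}\le\frac{e^{-y}}{2m}.$$
The last inequality uses $y>0.45$ and $\ln(2m)\ge\ln2$. A union bound over at most $m$ such pieces completes Step 2.

*Step 3.* On $\{h>\gamma/2\}$, condition (2) gives $h/(n\theta)\ge y$. Hence the expectation in (5) is at most $p+(1-p)e^{-y}$.

If $y\ge2\ln2$, Step 2 bounds this by $2e^{-y}\le e^{-y/2}$. Otherwise $1-e^{-y}\ge y/2$, and Step 1 bounds it by $1-y/(2e)\le e^{-y/6}$. In both cases (5) is at least $\theta y/6=\eta\gamma$. ∎

### Proof of Lemma 2

Condition on the earlier outer loops. Write $\Psi=\Psi_{s-1}$, $w=\tilde w_{s-1}$ and $g=\frac1n\sum_ig_i$. Let $M^t$ and $\pi_t$ be the average model and the density after $t$ inner iterations. Define
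$$P_t=\Phi(\Psi+M^t)-\Phi(\Psi).$$
By Jensen's inequality,
$$P_t=\theta\ln\mathbb E_{\pi_t}e^{M^t/\theta}\ge\mathbb E_{\pi_t}M^t.$$
For $t<m$, each model has at most $m$ tangents. Averaging Lemma 1 over $i_t$ therefore gives
$$\mathbb E[P_{t+1}\mid i_0,\dots,i_{t-1}]\ge(1-\eta)P_t+\eta g(x_t)-\eta\delta_s.$$

The initial model is the tangent of $g$ at $w$, whose slope is $a_s\nabla F(w)$. Thus $P_0\ge\min_XM^0\ge g(w)-a_sV$. Unrolling the recursion,
$$\mathbb EP_m\ge\mathbb E\Big[(1-\eta)^mg(w)+\sum_{t=0}^{m-1}\eta(1-\eta)^{m-1-t}g(x_t)\Big]-\delta_s-a_sVe^{-\eta m}.$$
The coefficients in the bracket are those defining $\bar x$. By convexity, the bracket is at least
$$g(\bar x)=A_sF(\tilde w_s)-A_{s-1}F(\tilde w_{s-1}).$$
Finally, $P_m=\Phi(\Psi_s)-\Phi(\Psi_{s-1})$. ∎

### Proof of Theorem 1

We have $A_S=4R^2/\epsilon$ and $\tau_s=2/(s+1)$. In every outer loop,
$$L_g\le\frac{16LR^2}{\epsilon S^2}\le16n,\qquad G_g\le\frac{8GR^2}{\epsilon S}.$$
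The choice of $m$ gives $m/\ln(2m)\ge Cn\Lambda/(2+\ln C)$. So (2) holds for large $C$.

We next check that $\sum_s\delta_s\le R^2$, using $mS\ge C\Lambda B$. If $B=\sqrt{d\Lambda}\,GR/\epsilon$, then
$$\eta G_g\le\frac{8R}{C\sqrt{d\Lambda}}\le\frac{\sqrt\theta}{88},$$
so every $\delta_s$ is zero. Otherwise,
$$\sum_s\delta_s\le\frac{576\cdot64\,\Lambda BR^2}{mS}\le R^2.$$

Convexity gives $g_i\le a_sf_i$, and so $\Psi_S\le\Psi_0+A_SF$. Let $t=e^{-\Lambda}$. For $u\in X$,
$$\Psi_S\big((1-t)w_*+tu\big)\le\Psi_0(w_*)+\Psi_0(u)+A_S(F^*+tV).$$
Restrict the integral defining $\Phi(\Psi_S)$ to $(1-t)w_*+tX$ and change variables. The Jacobian is $t^d$, so
$$\Phi(\Psi_S)-\Phi(\Psi_0)\le\Psi_0(w_*)+A_S(F^*+tV)+\theta d\Lambda.$$

Sum Lemma 2 over $s$ and divide by $A_S$. Since $\mathbb E\Psi_0(w_*)\le R^2/2$ and $\theta d\Lambda=R^2/2$,
$$\mathbb EF(\tilde w_S)-F^*\le\frac{2R^2}{A_S}+2Ve^{-\Lambda}=\epsilon.$$
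The complexity bound follows by substituting into $S(n+m)$. ∎

### Proof of Corollary 2

Let $\epsilon_j=2^{-j}V$. Every point of $X$ has error at most $\epsilon_0$. A point with expected error at most $\epsilon_{j-1}$ has expected squared distance at most $R_j^2=4\epsilon_j/\mu$ from $w_*$.

Apply Theorem 1 from that point with $R_j$ and $\epsilon_j$. Here $LR_j^2/\epsilon_j=4L/\mu$ and $GR_j/\epsilon_j=2G/\sqrt{\mu\epsilon_j}$. Summing the costs over $j\le\lceil\log_2(V/\epsilon)\rceil$ proves the claim. ∎

### Proof of Corollary 3

We use the standard inexact proximal point reduction. The function $F_k=F+\lambda\|\cdot-w_k\|^2$ is $\lambda$-strongly convex. Its components satisfy Assumption 1 with constants $2\lambda$ and $2G$. Its minimizer $z_k$ lies within $G/(2\lambda)$ of $w_k$.

Apply Corollary 2 on that ball with accuracy $\epsilon^2/(16\lambda)$ to obtain $w_{k+1}$. This costs $\tilde O(n+\sqrt d\,G/\epsilon)$ queries. Strong convexity gives $F_k(z_k)\le F(w_k)-\frac\lambda2\|z_k-w_k\|^2$, and $\nabla\hat F(w_k)=2\lambda(w_k-z_k)$. Therefore
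$$\mathbb EF(w_{k+1})\le\mathbb EF(w_k)-\frac{\mathbb E\|\nabla\hat F(w_k)\|^2}{8\lambda}+\frac{\epsilon^2}{16\lambda}.$$
Sum over $0\le k<K=\lceil16\lambda\Delta/\epsilon^2\rceil$, and output one of $w_0,\dots,w_{K-1}$ uniformly at random. ∎

## Lower Bounds

### Proof of Theorem 2

We first need one function that resists $k$ randomized queries in dimension $O(k)$. We use a maximum of signed coordinates [7] with local smoothing [25]. Random offsets prevent one smoothed gradient from exposing many coordinates.

**Lemma 5.** Let $p=96(k+1)$. There is a distribution over nonnegative convex functions $\phi$ on $\mathbb R^p$ with the following properties. Each is $1$-Lipschitz, has an $8p$-Lipschitz gradient, and vanishes at a point of norm $\sqrt p$. Every algorithm making at most $k$ queries outputs $\hat x$ with $\mathbb E\phi(\hat x)\ge1/5$.

*Proof.* A *cell* is a triple $(j,\sigma,t)\in[p]\times\{\pm1\}\times[p]$. Its value at $x$ is $1-\frac t{2p}-\sigma x_j$. For each coordinate $j$, independently mark one of its $2p$ cells uniformly at random. Let $\psi(x)$ be the maximum of $0$ and the values of the marked cells. With $r=1/(8p)$, define
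$$\phi(x)=\min_z\Big\{\psi(z)+\frac{\|x-z\|^2}{2r}\Big\}.$$
This Moreau envelope has the stated regularity, vanishes at the vector of marked signs, and satisfies $\phi\ge\psi-r/2$.

The minimizing $z$ lies within $r$ of $x$. Cells whose value at $x$ is below $\psi(x)-2r$ are inactive on a neighborhood of that ball. So the reply at $x$ is determined by the marked cells with value at least $\psi(x)-2r$.

*Simulating a query.* A *probe* asks whether a given cell is marked. Call a coordinate *resolved* once its marked cell is found or $p$ of its cells have been probed. In the latter case we reveal its marked cell for free.

Given $x$, let $u$ be the current maximum of $0$ and the values of the known marked cells. Repeatedly probe a highest-valued unprobed cell of an unresolved coordinate, updating $u$, until no such cell has value at least $u-2r$. At that point $u=\psi(x)$ and the reply is known.

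While the probed values exceed $u$, each probe succeeds with conditional probability at least $1/(2p)$, and a success ends this phase. So the phase takes at most $2p$ probes in expectation. Afterwards $u$ does not change. The interval $[u-2r,u]$ contains at most one cell for each pair $(j,\sigma)$, so at most $2p$ further probes are made.

Treat the output as one more query. The expected total number of probes is at most $4p(k+1)=p^2/24$. It exceeds $p^2/4$ with probability at most $1/6$.

*A good output needs many probes.* For every $j$, the $p$ cells with a sign $\sigma$ satisfying $\sigma\hat x_j\le0$ have value at least $1/2$ at $\hat x$. Hence, if $\psi(\hat x)<1/2$, the simulation has resolved every coordinate.

We may generate the marks as follows. Draw independent uniform $T_j\in[2p]$, and declare the $T_j$-th probed cell of coordinate $j$ marked. Marks not found in this way are placed uniformly among the unprobed cells. Resolving every coordinate then takes $Z=\sum_j\min\{T_j,p\}$ probes. Since $Z\le p^2$ and $\mathbb EZ\ge3p^2/4$, Markov's inequality gives $\mathbb P(Z\le p^2/4)\le1/3$.

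Thus $\psi(\hat x)\ge1/2$ with probability at least $1/2$, and $\mathbb E\phi(\hat x)\ge(1-r)/4\ge1/5$. ∎

We now take a direct sum, as in [8]. Set
$$k=\lceil2N/n\rceil,\qquad p=96(k+1),\qquad q=\min\{n,\lfloor d/p\rfloor\}.$$
Then $N/n\le p\le384N/n\le d$ and $qp\ge\frac12\min\{N,d\}$. Put
$$\rho=\frac R{\sqrt{qp}},\qquad\beta=\frac{H\rho^{1+\nu}}{2(8p)^\nu}.$$

Take $q$ disjoint blocks $x^{(1)},\dots,x^{(q)}$ of $p$ coordinates, and independent functions $\phi_1,\dots,\phi_q$ from Lemma 5. Assign the functions $\beta\phi_b(x^{(b)}/\rho)$ to $q$ distinct uniformly random indices. Set the other components to zero. Since
$$\|\nabla\phi_b(x)-\nabla\phi_b(y)\|\le\min\{2,8p\|x-y\|\}\le2\big(8p\|x-y\|\big)^\nu,$$
the Hölder condition holds. Each component has Lipschitz constant $\beta/\rho\le HR^\nu/2$. Also $F^*=0$, attained at a point of norm $R$.

The index sequence is independent of the instance. So block $b$ receives $N/n$ queries in expectation, and at most $k$ with probability at least $1/2$. This event depends only on the assignment and the algorithm's randomness. Condition on these and on the other blocks, and apply Lemma 5. Summing over blocks,
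$$\mathbb EF(\hat w)\ge\frac{q\beta}{10n}\ge c\,HR^{1+\nu}\frac{(qp)^{(1-\nu)/2}}{n\,p^{1+\nu}}.$$
The bounds on $p$ and $qp$ give the claim on average over instances, and hence for some instance. ∎

### Proof of Theorem 3

*Upper bound.* We use the usual splitting of a Hölder modulus [18]. For any $t>0$, Assumption 2 implies Assumption 1 with $G=H(tR)^\nu$ and $L=H(tR)^{\nu-1}$. Theorem 1 gives
$$\tilde O\Big(n+\sqrt{nQt^{\nu-1}}+\min\big\{Q^2t^{2\nu},\ \sqrt d\,Qt^\nu\big\}\Big).$$
The choice $t=(n/Q^3)^{1/(1+3\nu)}$ gives the first term of the minimum in (4). The choice $t=(n/(dQ))^{1/(1+\nu)}$ gives the second. The center-of-gravity method with full gradients is oblivious and uses $O(nd\ln Q)$ queries [7].

*Lower bound.* Let one uniformly random component be $n\sigma HR^\nu x_1$, with a uniform sign $\sigma$, and let the others be zero. With $N\le n/2$ queries, this component is missed with probability at least $1/2$. In that case the output is independent of $\sigma$. The expected error is then at least $HR^{1+\nu}/2>\epsilon$ overall. So $N>n/2$ is necessary.

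Pad the run to $N'=\max\{N,n\}\le2N$ queries. Either $N'>nd/400$, or Theorem 2 gives
$$\frac1Q\ge c\,n^\nu\min\Big\{N'^{-(1+3\nu)/2},\ d^{(1-\nu)/2}N'^{-(1+\nu)}\Big\}.$$
Solving for $N'$ proves (4). ∎

### Proof of Corollary 4

The upper bound follows from Theorem 3, since $G^2R^2/\epsilon^2\ge n$. The instances of Theorem 2 are Lipschitz. It remains to prove an $\Omega(n)$ bound with Lipschitz components.

Take $f_i(x)=G\sigma_ix_1$ with independent uniform signs. After $N\le n/4$ queries, the unseen signs have conditional mean zero, so $\mathbb EF(\hat w)\ge-GR\sqrt N/n$. Khintchine's inequality gives $\mathbb EF^*\le-GR/\sqrt{2n}$. The expected error therefore exceeds $GR/(5\sqrt n)$. Now conclude as in the proof of Theorem 3. ∎

### Proof of Theorem 4

We hide the links of a chain in random components, as in [26]. We shield them with a geometric version of the wall of [27].

**Lemma 6.** Let $n'\ge2k$ and $p\ge320k^2\ln n'$. There is a distribution over families of $n'$ nonnegative convex $1$-Lipschitz functions $\phi_i$ on $\mathbb R^p$, with a common zero of norm $\sqrt k$, such that the following holds. Every algorithm making at most $n'k/32$ queries outputs $\hat x$ with $\sum_i\phi_i(\hat x)\ge1/2$ with probability at least $1/2$.

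*Proof.* Let $u_1,\dots,u_k$ be a uniformly random orthonormal system and let $\alpha=1/(4k)$. For $0\le t\le k$, define
$$z_t=\sum_{j\le t}u_j,\qquad r_t=(k+1-t)\alpha\le\tfrac12,\qquad W_t=\operatorname{conv}\bigcup_{0\le s\le t}\operatorname{Ball}(z_s,r_s).$$
Put $W=W_k$ and
$$C_1=\{x:\langle u_1,x\rangle\ge1\},\qquad C_j=\{x:\langle u_{j-1}-u_j,x\rangle\le\alpha\}\quad(2\le j\le k).$$
Choose distinct uniformly random indices $I_1,\dots,I_k$. Let $\phi_{I_j}=\operatorname{dist}(\cdot,W\cap C_j)$, and let all other components be $\operatorname{dist}(\cdot,W)$. They all vanish at $z_k$. We use subgradient $0$ on the set itself, so each reply is determined by a projection.

*A simulated oracle.* Start at stage $t=0$. On a query $(i,x)$, first increase $t$ by one if $t<k$ and $i=I_{t+1}$. Then answer using $W_t\cap C_j$ if $i=I_j$ for some $j\le t$, and using $W_t$ otherwise.

At stage $t$, write $x^\perp$ for the part of $x$ orthogonal to $u_1,\dots,u_t$. Let $\mathcal E$ be the event that every query, and the output, satisfies at its stage
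$$|\langle u_j,x\rangle|\le\alpha\|x^\perp\|\qquad\text{for all }j>t.\tag{7}$$
The simulated run through stage $t$ does not depend on $u_{t+1},\dots,u_k$. By Lemma 4(b), each inequality in (7) fails with probability at most $2e^{-p/(64k^2)}\le2n'^{-5}$. There are at most $(n'k/32+1)k$ of them, so $\mathbb P(\mathcal E)\ge5/6$.

*On $\mathcal E$, all simulated replies are correct.* Let $v$ be the projection used at stage $t$. The set projected onto is invariant under orthogonal maps fixing $u_1,\dots,u_t$. Hence $v^\perp$ is a multiple of $x^\perp$. Also $\|v^\perp\|\le r_0\le1/2$.

Write $x-v=y+y'$. Here $y$ is normal to $W_t$ at $v$, and $y'$ is either zero or normal to the constraint $C_j$ in use. This decomposition exists because $z_t\in C_j\cap\operatorname{int}W_t$ for $j\le t$.

Since $y'^\perp=0$, the vector $y^\perp$ is a multiple of $x^\perp$. By (7), for $s>t$,
$$\langle y,z_s\rangle+r_s\|y\|\le\langle y,z_t\rangle+\big((s-t)\alpha+r_s\big)\|y\|=\langle y,z_t\rangle+r_t\|y\|\le\langle y,v\rangle.$$
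So $y$ is also normal to $W$ at $v$, and replacing $W_t$ by $W$ does not change the projection.

The remaining case is $i=I_j$ with $j\ge t+2$. There (7) gives $\langle u_{j-1}-u_j,v\rangle\le2\alpha\|v^\perp\|\le\alpha$. So $v\in C_j$, and the reply is again correct.

*The simulation advances slowly.* When stage $t<k$ begins, $I_{t+1}$ is uniform on at least $n'/2$ indices. The replies do not depend on it until it is queried. The stage therefore ends within $n'/8$ queries with probability at most $1/4$.

Reaching stage $k$ within $n'k/32$ queries requires at least $3k/4$ such short stages. By Markov's inequality, this has probability at most $1/3$.

*The output has large error.* With probability at least $1/2$, the event $\mathcal E$ holds and the final stage satisfies $t<k$. Put $D_j=\phi_{I_j}(\hat x)$. The projection argument gives $\operatorname{dist}(\hat x,W_t)=\operatorname{dist}(\hat x,W)\le D_1$. Hence (7) implies $\langle u_k,\hat x\rangle\le\alpha(1+D_1)$. We also have
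$$1-\langle u_1,\hat x\rangle\le D_1,\qquad\langle u_{j-1}-u_j,\hat x\rangle\le\alpha+\sqrt2D_j\quad(j\ge2).$$
Adding these inequalities gives $1\le k\alpha+\sqrt2\sum_jD_j$. Therefore $\sum_jD_j\ge1/2$. ∎

To finish, set
$$p=\lceil320k^2\ln n\rceil,\qquad q=\lfloor d/p\rfloor,\qquad n'=\lfloor n/q\rfloor,\qquad\rho=R/\sqrt{qk}.$$
Since $p\le d\le n$, we have $n'\ge p\ge2k$.

Take $q$ disjoint blocks of $p$ coordinates and $q$ disjoint groups of $n'$ indices. On group $b$, use the functions $G\rho\,\phi_i(x^{(b)}/\rho)$ from an independent copy of Lemma 6. Set any remaining components to zero. Then $F^*=0$, attained at a point of norm $R$.

Since $n'\ge n/(2q)$, at most $q/4$ groups receive more than $n'k/32$ queries. For each group, apply Lemma 6 to the algorithm that simulates the other groups and stops before exceeding this budget. It follows that, in expectation, at least $q/2-q/4$ groups contribute at least $G\rho/(2n)$ each to $F(\hat w)$. Thus
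$$\mathbb EF(\hat w)\ge\frac{G\rho q}{8n}=\frac{GR}{8n}\sqrt{\frac qk}.$$
The bound $q\ge d/(2p)$ completes the proof. ∎
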